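\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\pp}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\wM}{\widehat M}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\renewcommand{\Re}{\operatorname{Re}}

\title{On the convergence of pluriclosed flow on Hopf surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On every Hopf surface, the pluriclosed flow from any pluriclosed metric exists for all time and converges to a steady soliton. In class $1$ it converges modulo biholomorphisms. In class $0$ the complex structure jumps in the limit to the adjacent one of class $1$. This proves a conjecture of Streets. The classification of compact steady soliton surfaces by Zhang and Zhou follows as the self-similar case.
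\end{abstract}

\maketitle

\section{Introduction}

Let $(M,J)$ be a compact connected complex surface. The pluriclosed flow \cite{ST10} evolves a Hermitian metric with $\p\pp\omega=0$ by
\begin{equation}\label{flow}
\p_t\omega=-\rho_B^{1,1},
\end{equation}
where $\rho_B$ is the Bismut Ricci form. A steady soliton is a pair $(g,f)$ with $g$ pluriclosed, $\Ric+\nabla^2f=\frac14H^2$ and $d^*H+\iota_{\nabla f}H=0$, where $H=-d^c\omega$. It generates a solution of \eqref{flow} that moves by biholomorphisms \cite[Proposition 4.1]{SU22}.

Streets \cite[Theorem 1.1]{S19} showed that a non-K\"ahler compact soliton surface is a Hopf surface, and constructed a soliton $g_0$ on each Hopf surface of class $1$. Zhang and Zhou \cite[Theorems 1.1 and 1.2]{ZZ} proved that there are no others: class $0$ surfaces carry no soliton, and in class $1$ the soliton is unique up to scaling and biholomorphism.

These results concern self-similar solutions. Streets conjectured that the same picture describes the limit of \emph{every} solution \cite[Conjecture 7.6]{S20}. For arbitrary initial data this was proved by Garcia-Fernandez, Jordan and Streets \cite{GJS} on the Hopf surfaces that carry a Bismut-flat metric, that is, in class $1$ with eigenvalues of equal modulus. On other surfaces of class $1$, convergence was known within a symmetric ansatz \cite[Proposition 4.1]{SU21}; see also \cite{Lee} on local stability. The recent existence theorem of \cite{S26} requires a K\"ahler background. We prove the conjecture for all Hopf surfaces, primary or secondary.

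\begin{theorem}\label{thmA}
On a Hopf surface, the solution of \eqref{flow} starting from any pluriclosed metric exists for all $t\ge0$.
\end{theorem}

This is the Streets--Tian existence conjecture \cite[Conjecture 5.2]{ST13} for these surfaces. To state the second result, let $(M_0,J_0)$ be $(M,J)$ itself if it has class $1$. If it has class $0$, let $(M_0,J_0)$ be the class $1$ surface obtained by deleting the off-diagonal term of the deck transformations (Section \ref{sHopf}). Let $g_0$ be the soliton of Streets on $M_0$.

\begin{theorem}\label{thmB}
Let $g(t)$ be any solution of \eqref{flow} on a Hopf surface $(M,J)$. There are $\kappa>0$ and diffeomorphisms $\Phi_t:M_0\to M$ such that
\[
\Phi_t^*g(t)\to\kappa g_0,\qquad \Phi_t^*J\to J_0\qquad\text{in $C^\infty$ as $t\to\infty$}.
\]
If $(M,J)$ has class $1$, the $\Phi_t$ can be taken biholomorphic.
\end{theorem}

The constant $\kappa$ is determined by the initial area of an elliptic curve. We do not claim a rate of convergence. The proof does not use the main theorems of \cite{ZZ}, and it recovers them.

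\begin{corollary}\label{cor}
Let $g(t)$ solve \eqref{flow} on a Hopf surface. Suppose that, for some $t_j\to\infty$, each $g(t_j)$ agrees with $g(0)$ up to scaling and biholomorphism. Then the surface has class $1$, and $g(0)$ agrees with $g_0$ up to scaling and biholomorphism. In particular this holds for all steady solitons and all breathers.
\end{corollary}

Here is the plan of the proof. By \cite{GJS}, the flow can be viewed as a Hermitian--Yang--Mills flow on a holomorphic Courant algebroid. We use a rank two version of this idea, involving two metrics on the tangent bundle. When $g_0$ is not Bismut-flat there is no fixed metric to compare them with. Instead we build a moving comparison metric from one solution $\tau$ of the heat equation of $g(t)$ on the universal cover. The main danger is then the growth of a long neck, which we exclude by a two-point maximum principle. In class $0$ we must first show that the off-diagonal term becomes negligible. Finally, the equality cases of our maximum principles identify the limit explicitly.

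\medskip\noindent\textbf{Notation and Conventions.}
\begin{itemize}
\item $\omega=\sqrt{-1}g_{i\bar j}dz_i\wedge d\bar z_j$, $D=\det(g_{i\bar j})$, $\Delta=g^{i\bar j}\p_i\p_{\bar j}$ and $\Box=\p_t-\Delta$.
\item $\nabla=\nabla'+\nabla''$ is the Chern connection. Distances and norms of forms are taken with $g(t)$.
\item $C$ denotes a positive constant independent of time, and $A\approx B$ means $C^{-1}B\le A\le CB$.
\end{itemize}

\section{Preliminaries}

\subsection{Hopf surfaces}\label{sHopf}
Let $W=\C^2\setminus\{0\}$ and $M=W/\Gamma$. By Kodaira \cite[Theorem 30]{Kod}, $\Gamma$ has a finite index subgroup generated by
\[
\gamma(z)=\bigl(\alpha(z_1+\lambda z_2^m),\beta z_2\bigr),\qquad a:=\log|\alpha|\le b:=\log|\beta|<0.
\]
In \emph{class $1$} we have $\lambda=0$, and we put $m=1$. In \emph{class $0$} we have $\alpha=\beta^m$, and we can arrange $\lambda=1$. Automorphisms of $W$ extend to $\C^2$ fixing $0$, so no conjugate of $\gamma$ expands. After passing to a power, $\gamma$ is therefore central.

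All estimates are made on $\wM=W/\langle\gamma\rangle$, which has $b_2=h^{1,0}=0$ and $h^{2,1}=1$. It carries the nowhere vanishing holomorphic vector field
\[
X=mz_1\p_1+z_2\p_2.
\]
The centralizer of $\gamma$ is known \cite{Weh}, and it gives the following description of $\Gamma$.
\begin{itemize}
\item In class $1$ with $a=b$, the group $\Gamma$ is linear.
\item In class $1$ with $a<b$, the centralizer is diagonal unless $\alpha=\beta^n$ for some $n\ge2$. In that case $\Gamma$ acts on the span of $z_1,z_2^n$, with $\gamma$ acting as a scalar. Averaging gives an invariant complement to $\C z_2^n$, which we take as the new $\C z_1$. So in both cases $\Gamma$ is diagonal.
\item In class $0$, the elements of $\Gamma$ have the form $(d^m(z_1+\lambda\mu z_2^m),dz_2)$. Each has a power in $\langle\gamma\rangle$, so $\mu=b^{-1}\log|d|$. Write $\Gamma=\Gamma_\lambda$ and let $\lambda\ge0$ vary. The diagonal group $\Gamma_0$ acts freely, since its elements with $|d|=1$ lie in $\Gamma$. We set $M_0=W/\Gamma_0$.
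\end{itemize}
In class $1$ we write $\Gamma_0=\Gamma$.

A change of coordinates $Z=(\mu_1(z_1-\nu z_2^m),\mu_2z_2)$, with $\mu_i>0$ and $\nu\in\C$, is called \emph{admissible}. In class $1$ we also require $\nu=0$, and $\mu_1=\mu_2$ if $a=b$. Such a change preserves $X$ and replaces $\lambda$ by $\lambda\mu_1\mu_2^{-m}$. We fix a closed spherical shell $\Sigma\subset W$ that meets every $\gamma$-orbit for every $\lambda\in[0,1]$.

We recall the solitons on $M_0$. If $a<b$, put $w_i=\log z_i$ and $x=\frac ba\log|z_1|^2-\log|z_2|^2$. By \cite[Proposition 2.5]{SU21}, the soliton is
\begin{equation}\label{sol}
g_0=\frac{b^2}{a^2}k|dw_1|^2+(1-k)|dw_2|^2,\qquad \frac{dk}{dx}=k(1-k)\Bigl(\bigl(1-\tfrac ab\bigr)k+\tfrac ab\Bigr),
\end{equation}
where $0<k<1$. Different solutions $k$ are translates of each other, so the metrics differ by diagonal automorphisms.

If $a=b$, then $g_0=Q(dz,dz)/Q(z,z)$, where $Q$ is a positive Hermitian form that $\Gamma_0$ preserves up to scale. The scale factor is necessarily $|\det|$. So if $Q(S\cdot,\cdot)$ is another such form, then $S$ commutes with $\Gamma_0$, and $S^{1/2}$ identifies the two metrics. This observation is taken from \cite{ZZ}.

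In both cases we call these metrics \emph{models}. They form a single $\Aut(M_0)$-orbit, and each restricts to $\frac{b^2}{a^2}|dw_1|^2$ on $\{z_2=0\}$.

\subsection{Caloric metrics}
Put $T_{ik\bar l}=\p_ig_{k\bar l}-\p_kg_{i\bar l}$ and $\eta_i=g^{k\bar l}T_{ik\bar l}$. By \cite{ST10}, the flow has a unique solution on a maximal interval $[0,T_{\max})$, and on a surface it reads
\begin{equation}\label{pcf}
\p_tg_{i\bar j}=\p_i\p_{\bar j}\log D-\p_{\bar j}\eta_i-\p_i\overline{\eta_j}=-S_{i\bar j}+qg_{i\bar j}.
\end{equation}
Here $S$ is the second Chern--Ricci curvature and $q=D^{-1}g^{k\bar l}T_{12\bar l}\overline{T_{12\bar k}}$. Taking the trace gives $\Box\log D=2q$.

We call a time-dependent Hermitian metric $h$ on a holomorphic bundle \emph{caloric} if it solves Donaldson's flow \cite{Don} with respect to $g(t)$. In a holomorphic frame this means
\begin{equation}\label{cal}
h^{-1}\p_th=g^{i\bar j}\p_{\bar j}A_i,\qquad A=h^{-1}\p h.
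\end{equation}
The property is preserved by duals, tensor products, and multiplication by $e^u$ with $\Box u=0$. By \eqref{pcf}, the metric $\hat h=D^{-1/2}g$ on $T^{1,0}W$ is caloric.

For a caloric metric, the time derivative cancels the curvature term in the Bochner formula. Thus every smooth section $\sigma$ satisfies
\begin{equation}\label{boch}
\Box|\sigma|^2=2\Re\langle\mathcal L\sigma,\sigma\rangle-|\nabla'\sigma|^2-|\nabla''\sigma|^2,\qquad \mathcal L=\p_t-g^{i\bar j}\nabla_i\nabla_{\bar j}.
\end{equation}
In particular, $|\sigma|^2$ is a subsolution when $\sigma$ is holomorphic and independent of time.

The next lemma is the Calabi-type estimate of \cite{JS,GJS}.

\begin{lemma}\label{calabi}
For a caloric metric, $\Box|A|^2\le-|\nabla'A|^2$. In particular, if $u$ is real and $\Box u=0$, then $\Box|\p u|^2\le-|\nabla'\p u|^2$.
\end{lemma}

\begin{proof}
Let $F_{i\bar j}=\p_{\bar j}A_i$. Then $\p_tA_k=g^{i\bar j}\nabla_kF_{i\bar j}$, and the Bianchi identity gives $\mathcal LA_k=-g^{i\bar j}T_{ki}^pF_{p\bar j}$. In dimension two this implies $|\langle\mathcal LA,A\rangle|\le\sqrt q\,|F||A|$. By \eqref{pcf}, the cotangent factor adds the term $-q|A|^2$ to \eqref{boch}. Hence
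\[
\Box|A|^2\le-|\nabla'A|^2-(|F|-\sqrt q\,|A|)^2.
\]
For the last statement take $h=e^u$.
\end{proof}

Let $P_{r,t}$ be the solution operator of $\Box u=0$ from time $r$ to time $t$, on $\wM$ or a finite cover. The function $2(t-r)|\p u|^2+u^2$ is a subsolution, so
\begin{equation}\label{smooth}
|\p P_{r,t}\varphi|\le(t-r)^{-1/2}\sup|\varphi|.
\end{equation}

Choose a smooth real function on $W$ that increases by $1$ under $\gamma$, and evolve it by the heat equation. Its increment solves a linear parabolic equation on $\wM$, so we obtain $\tau$ on $W\times[0,T_{\max})$ with
\begin{equation}\label{tau}
\Box\tau=0,\qquad \tau\circ\gamma=\tau+1,\qquad|\p\tau|\le C.
\end{equation}
The last bound follows from Lemma \ref{calabi}.

\section{Proof of main theorems}

\subsection{A second caloric metric}
The following is a two-dimensional form of the construction in \cite{GJS}. The extension behind it is the canonical extension studied in \cite{Tel}.

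\begin{proposition}\label{second}
Let $X$ be any nowhere vanishing holomorphic vector field on $\wM$. There is a caloric metric $\hat h'$ on $T^{1,0}W$ with $\gamma^*\hat h'=|\alpha\beta|\hat h'$ and
\[
g=\hat h/\hat h'(X,X),\qquad \hat h'\approx\hat h.
\]
In particular $|X|_g\approx1$.
\end{proposition}

\begin{proof}
Let $\Omega=dz_1\wedge dz_2$, and let $\xi$ be a $(1,0)$-form on $\wM$ with $\xi(X)=1$. Then $\p_{\bar l}\xi=f_{\bar l}\,\iota_X\Omega$ for some $(0,1)$-form $f$. As $\xi$ varies, $f\otimes\Omega$ runs through one class in $H^{2,1}(\wM)$. This class is nonzero because $h^{1,0}=0$.

The class of $\p\omega$ is also nonzero. Indeed, if $\p\omega=\pp\phi$, then $\omega-\phi-\bar\phi$ is closed with positive square, contradicting $b_2=0$. Since $h^{2,1}=1$, we can choose $\xi$ and a nonzero constant multiple $\vartheta$ of $\iota_X\Omega$ so that, at $t=0$,
\begin{equation}\label{xi}
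\p_{\bar l}\xi=-T_{12\bar l}\,\vartheta.
\end{equation}

Put $R=\p_2\eta_1-\p_1\eta_2=\p_k(g^{k\bar l}T_{12\bar l})$. By \eqref{pcf}, $\p_tT_{12\bar l}=\p_{\bar l}R$. We evolve $\xi$ by the $\gamma$-invariant equation $\p_t\xi=-R\vartheta$, which preserves \eqref{xi} and $\xi(X)=1$. Define
\[
\hat h'=D^{-1/2}|\xi|^2+D^{1/2}|\vartheta|^2.
\]

To see that $\hat h'$ is caloric, choose locally a holomorphic $1$-form $\varphi$ with $\varphi(X)=1$ and write $\xi=\varphi-B\vartheta$. Then $B_{\bar l}=T_{12\bar l}$ and $\p_tB=R$. We have
\[
\p_kg^{k\bar l}=g^{p\bar l}(\eta_p-\p_p\log D),\qquad g^{p\bar l}\eta_pT_{12\bar l}=-\eta_1\eta_2+\eta_2\eta_1=0.
\]
With $\psi=\frac12\log D$, it follows that
\[
\Box B=-2g^{k\bar l}\psi_kB_{\bar l},\qquad \Box\psi=q=e^{-2\psi}|\pp B|^2.
\]
These two equations are exactly \eqref{cal} for the metric $e^{-\psi}|v_1-Bv_2|^2+e^{\psi}|v_2|^2$, as one checks at a point where $B=0$. That metric is $\hat h'$ in the holomorphic coframe $(\varphi,\vartheta)$.

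Since $\hat h'(X,X)=D^{-1/2}$, the formula for $g$ holds. Both $\hat h$ and $\hat h'$ are multiplied by $|\alpha\beta|$ under $\gamma$. So the squared norms of the identity map from $\hat h$ to $\hat h'$, and of its inverse, are functions on $\wM$. They are subsolutions by \eqref{boch}, hence bounded.
\end{proof}

In class $0$, let $N=z_2^m\p_1$. Applying the proposition to $X$ and $X+N$ gives $|N|_g\le C$. Since $\gamma$ is the time-one map of $(\log\beta)X+\lambda N$, we obtain
\begin{equation}\label{disp}
d(p,\gamma p)\le C\qquad\text{for all $p\in W$, in class $0$}.
\end{equation}
From now on $X=mz_1\p_1+z_2\p_2$.

\subsection{A moving frame}
The metrics $h=e^{-(a+b)\tau}\hat h$ and $h'=e^{-(a+b)\tau}\hat h'$ are caloric and $\gamma$-invariant, and $g\approx h/|X|_h^2$. An admissible change of coordinates, or the addition of a constant to $\tau$, multiplies $h$ and $h'$ by a common constant. Define
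\begin{align*}
s_1&=e^{-a\tau}(z_1-\lambda\tau z_2^m),&s_2&=e^{-b\tau}z_2,\\
\theta_1&=e^{-a\tau}\bigl(dz_1-\lambda\tau\,d(z_2^m)\bigr),&\theta_2&=e^{-b\tau}dz_2,\\
E_1&=e^{a\tau}\p_1,&E_2&=e^{b\tau}(\p_2+\lambda\tau mz_2^{m-1}\p_1).
\end{align*}
Under $\gamma$, each of these is multiplied by a constant of modulus one. The frame $E_i$ is dual to $\theta_i$, and
\begin{equation}\label{frame}
\begin{gathered}
|E_1\wedge E_2|_h=1,\qquad X=ms_1E_1+s_2E_2,\\
ds_1=\theta_1-(as_1+\lambda s_2^m)d\tau,\qquad ds_2=\theta_2-bs_2\,d\tau.
\end{gathered}
\end{equation}
We put
\[
|s|^2=|s_1|^2+|s_2|^2,\quad U=\log|s|^2,\quad u_i=\log|s_i|^2,\quad \eps(t)=\lambda\sup|s_2|^{m-1}.
\]

The functions $|E_1|_h^2$ and $|s_2|^2$ are squared norms of holomorphic sections for caloric metrics, so their suprema do not increase. In class $1$ the same is true of $|E_2|_h^2$. To treat $E_2$ in general, let
\[
V_1=\lambda mz_2^{m-1}\p_1,\qquad V_2=\p_2+\tau V_1,
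\]
measured with the caloric metric $e^{2b\tau}h$. Then $|V_1|=\lambda m|s_2|^{m-1}|E_1|_h$ and $|V_2|=|E_2|_h$. Since $\nabla''V_2=V_1\pp\tau$ and $\mathcal LV_2=-g^{i\bar j}\tau_{\bar j}\nabla_iV_1$, formula \eqref{boch} gives
\begin{equation}\label{V}
\Box|V_1|^2=-|\nabla'V_1|^2,\qquad
\Box|V_2|^2\le C|\nabla'V_1||V_2|-|\nabla'V_2|^2-|\p\tau|^2|V_1|^2.
\end{equation}
By Cauchy's inequality, every positive function $\rho$ on $\wM$, possibly depending on time, satisfies
\begin{equation}\label{rho}
\Box(|V_2|^2+\rho|V_1|^2)\le(\Box\rho-|\p\tau|^2)|V_1|^2+\frac C\rho\bigl(|V_2|^2+|\p\rho|^2|V_1|^2\bigr).
\end{equation}
These inequalities also hold with $h'$ in place of $h$.

\begin{lemma}\label{basic}
Suppose that $|E_1|_h$, $|E_2|_h$ and $\eps$ are bounded on some time interval. On that interval, with constants depending on these bounds,
\begin{gather}
g\approx(|\theta_1|^2+|\theta_2|^2)/|s|^2,\label{g}\\
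|\p U|\le C,\qquad -C\le\Box U\le C\eps,\qquad \Box u_1\ge-C\eps|s|^2/|s_1|^2.\label{U}
\end{gather}
If also $\lambda\le1$ and $U$ is bounded, then on each compact subset of $W$ the function $\tau$ is bounded and $g\approx|dz|^2$.
\end{lemma}

\begin{proof}
The first line of \eqref{frame} gives \eqref{g}. In particular $|\theta_i|\approx|s|$.

View $\sigma=(z_1-\lambda\tau z_2^m,z_2)$ as a section of the trivial bundle with the caloric metric $\operatorname{diag}(e^{-2a\tau},e^{-2b\tau})$, so that $|\sigma|=|s|$. We have
\[
\nabla''\sigma=(-\lambda z_2^m\pp\tau,0),\qquad \mathcal L\sigma=(\lambda g^{i\bar j}\tau_{\bar j}\nabla_iz_2^m,0).
\]
Thus $|\nabla'\sigma|\le C|s|$ and $|\nabla''\sigma|+|\mathcal L\sigma|\le C\eps|s|$. Now insert \eqref{boch} in the identity
\[
\Box\log|\sigma|^2=|\sigma|^{-2}\Box|\sigma|^2+|\sigma|^{-4}\bigl|\p|\sigma|^2\bigr|^2.
\]
The bounds for $U$ follow from $|\p|\sigma|^2|\le|\sigma|(|\nabla'\sigma|+|\nabla''\sigma|)$. For $u_1$, apply the same identity to the first component $\sigma_1$. As a section of a line bundle, it satisfies $|\p|\sigma_1|^2|\ge|\sigma_1|\,\bigl||\nabla'\sigma_1|-|\nabla''\sigma_1|\bigr|$.

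Finally, regard $|s|$ as a function of $(z,\tau,\lambda)$. It tends to $0$ as $\tau\to-\infty$ and to $\infty$ as $\tau\to\infty$, uniformly for $\lambda\in[0,1]$ and $z$ in a compact subset of $W$. This and \eqref{g} prove the last statement.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}
We prove a short-time estimate that does not depend on the starting time.

\begin{lemma}\label{persist}
Suppose that in some admissible coordinates $\lambda\le1$ and $\Lambda^{-1}|dz|^2\le g(t_0)\le\Lambda|dz|^2$ on $\Sigma$. Normalize $\tau(\cdot,t_0)$ to vanish at a point of $\Sigma$. Let $\mathcal K\subset W$ and $I\subset(0,\infty)$ be compact. Then $g,g^{-1},\hat h,\hat h',\tau$ and all their derivatives are bounded on
\[
\mathcal K\times\bigl((t_0+I)\cap[0,T_{\max})\bigr).
\]
The bounds depend on $\Lambda$, $\mathcal K$, $I$ and the order of the derivative, but not on $t_0$ or on the coordinates.
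\end{lemma}

\begin{proof}
At time $t_0$ the function $\tau$ is bounded on $\Sigma$ by \eqref{tau}. Hence $|E_i|_h$, $|V_1|$ and $U$ are bounded at that time. The functions $|E_1|_h$ and $|s_2|$ stay bounded. By \eqref{rho} with $\rho=1$, so does $|E_2|_h$ for a bounded length of time. Then \eqref{U} bounds $U$. By Lemma \ref{basic} and Proposition \ref{second}, $\tau$ is locally bounded and $g,\hat h,\hat h'$ are locally uniformly equivalent to $|dz|^2$.

Let $A=\hat h^{-1}\p\hat h$. By \eqref{boch}, $\Box\tr\hat h\le-C^{-1}|A|^2$. Let $\zeta$ be a space-time cutoff, and consider $\zeta^2|A|^2+L\tr\hat h$ for a constant $L$. At a maximum with $\zeta>0$ its gradient vanishes, so $\zeta^2|\p|A|^2|\le C\zeta|A|^2+CL|A|$. Lemma \ref{calabi} then gives
\[
0\le C|A|^2+CL|A|/\zeta-C^{-1}L|A|^2.
\]
For large $L$ this bounds $\zeta|A|$. The same argument applies to $\hat h'$.

By \eqref{cal}, each entry of $\hat h$ and $\hat h'$ now solves a uniformly parabolic linear equation with bounded right-hand side. The coefficients come from $g=\hat h/\hat h'(X,X)$. The Krylov--Safonov estimate makes them H\"older continuous, and the $W^{2,1}_p$ and Schauder estimates give all higher derivatives.
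\end{proof}

Apply the lemma with $t_0=0$. If $T_{\max}$ were finite, $g(t)$ would converge smoothly to a pluriclosed metric as $t\to T_{\max}$, and the flow could be continued. This proves Theorem \ref{thmA}.\qed

\subsection{Decay in class 0}
In this subsection $M$ has class $0$ and $\lambda=1$.

\begin{lemma}\label{decay}
There is $\delta\in(0,1)$ such that $|V_1|^2\le Ct^{-\delta}$ and $|V_2|^2\le Ct^{1-\delta}$ for $t\ge1$.
\end{lemma}

\begin{proof}
We first bound $|\p\tau|^2$ from below on average. Fix $(p,t)$ and let $\varphi=\cos\pi(\tau-\tau(p,t))$. Then $\varphi\circ\gamma=-\varphi$ and $\Box\varphi=\pi^2\varphi|\p\tau|^2$. On the double cover of $\wM$, Duhamel's formula gives
\[
1=P_{t-t_1,t}\varphi(p)+\pi^2\int_{t-t_1}^tP_{r,t}(\varphi|\p\tau|^2)(p)\,dr.
\]
The function $P_{t-t_1,t}\varphi$ changes sign under $\gamma$. By \eqref{smooth} and \eqref{disp}, it is at most $Ct_1^{-1/2}$. Fix $t_1\ge1$ so that this is at most $\frac12$. Then
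\[
\int_{t-t_1}^tP_{r,t}|\p\tau|^2\,dr\ge\frac1{2\pi^2}\qquad\text{for }t\ge t_1.
\]

Let $w=\int_0^te^{r-t}P_{r,t}|\p\tau|^2\,dr$, so that $\Box w=|\p\tau|^2-w$. For $t\ge t_1$ we have $w\ge c_0$ for a constant $c_0>0$. Also $|\p w|\le C$ by \eqref{smooth}. Take $\rho=\Lambda t+w$ in \eqref{rho}, and put $Y=|V_2|^2+\rho|V_1|^2$. For a large constant $\Lambda$ and $t\ge t_1$,
\[
\Box Y\le\Bigl(\Lambda-\frac{c_0}2\Bigr)|V_1|^2+\frac{C}{\Lambda t}|V_2|^2\le\frac{1-\delta}{t}\,Y,\qquad\delta=\frac{c_0}{2\Lambda}.
\]
Hence $Y\le Ct^{1-\delta}$.
\end{proof}

The next two lemmas improve this, first for $m\ge2$ and then for $m=1$.

\begin{lemma}\label{fast}
If $m\ge2$, then $\sup|s_2|$ decays faster than any power of $t$, and $|E_2|_h\le C$.
\end{lemma}

\begin{proof}
Throughout, $t$ is large. On $\{z_2\ne0\}$ let
\[
y=z_1z_2^{-m}-\tau=s_1/s_2^m.
\]
Then $\Box y=0$ and $|\pp y|\le C$. By \eqref{frame}, $|X|_h\ge|s_2|/|E_1|_h$ and $|X|_h\ge|s_1|/|E_2|_h$. Since $N=s_2^mE_1$ and $yN=s_1E_1$, Lemma \ref{decay} gives
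\[
|N|_g\le C|V_1|\le Ct^{-\delta/2},\qquad |yN|_g\le C|E_2|_h\le Ct^{(1-\delta)/2}.
\]
Thus $|N\tau|\le\frac14$. From $Ny=1-N\tau$ we get $|\p y|\ge\frac34|N|_g^{-1}\gg|\pp y|$. So $\ell=\log|y|^2$ satisfies
\begin{equation}\label{ell}
|\p\ell|^2\ge C^{-1}t^\delta(|y|^{-2}+t^{-1}),\qquad
|\Box\ell|\le\frac{2|\p y||\pp y|}{|y|^2}\le\frac{C|\p\ell|}{|y|}.
\end{equation}

Fix $n>\max(2m,2/\delta)$; constants may now depend on $n$. Put $\rho=t^{\delta/2}$, $r=|y|^{2/n}$, and
\[
Y=\log\bigl(\rho|s_2|^{2m/n}+|s_1|^{2/n}\bigr)=\tfrac mnu_2+\log(\rho+r).
\]
The function $Y$ is continuous on $\wM$. Both exponents are less than one, and each $s_i$ has nonzero differential at its zeros. For $s_1$ this holds because $(N+\bar N)y\neq0$. Hence $Y$ has no spatial maximum on $\{s_1s_2=0\}$. Elsewhere $\Box u_2=0$, and
\[
\Box Y=\frac{\rho'}{\rho+r}+\frac{r\,\Box\ell}{n(\rho+r)}-G,\qquad G=\frac{\rho r|\p\ell|^2}{n^2(\rho+r)^2}.
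\]

If $r\le\rho$, the middle term is at most $G/2$ by \eqref{ell}, because $|y||\p\ell|\ge C^{-1}t^{\delta/2}$. If $r\ge\rho$, Cauchy's inequality bounds it by
\[
G/2+Cr\rho^{-1}|y|^{-2}\le G/2+C\rho^{-n}.
\]
For the first term, consider $r\le1$ and $r\ge1$ separately to find
\[
(\rho+r)G\ge C^{-1}\min(\rho,r)\,t^\delta(r^{-n}+t^{-1})\ge C^{-1}t^{\delta-1}\ge2\rho'.
\]
Therefore $\Box Y\le Ct^{-n\delta/2}$, which is integrable in time. It follows that $Y\le C$, and so $|s_2|\le Ct^{-n\delta/(4m)}$. Since $n$ can be arbitrarily large, the first assertion follows.

In particular $|V_1|^2\le Ct^{-3}$. With $\rho=t^2$, inequality \eqref{rho} becomes
\begin{equation}\label{almost}
\Box(|V_2|^2+t^2|V_1|^2)\le Ct^{-2}(1+|V_2|^2),
\end{equation}
which bounds $|V_2|=|E_2|_h$.
\end{proof}

When $a=b$, the map $\gamma$ is linear. So for $A=\hat h^{-1}\p\hat h$, the norm $|A|$ is a function on $\wM$.

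\begin{lemma}\label{jordan}
If $m=1$, then $|A|\le Ct^{-\delta}$.
\end{lemma}

\begin{proof}
Here $V_1=\p_1$, the sections $V_i$ are measured with $\hat h$, and $|V_1\wedge V_2|=1$. Hence
\[
|A|\le|AV_1||V_2|+|AV_2||V_1|.
\]
Also $\nabla'V_1=AV_1$ and $\nabla'V_2=AV_2+V_1\p\tau$. For $t_0\ge1$, consider $Y=t_0^{1-\delta}|V_1|^2+t_0^{-\delta}|V_2|^2$ on $[t_0,2t_0]$. By Lemma \ref{decay} and \eqref{V}, we have $Y\le Ct_0^{1-2\delta}$ and
\[
\Box Y\le-\tfrac12\bigl(t_0^{1-\delta}|AV_1|^2+t_0^{-\delta}|AV_2|^2\bigr)+Ct_0^{-2\delta}\le-C^{-1}|A|^2+Ct_0^{-2\delta}.
\]
By Lemma \ref{calabi}, $\Box\bigl((t-t_0)|A|^2+CY\bigr)\le C't_0^{-2\delta}$. At $t=2t_0$ the maximum principle gives $|A|^2\le Ct_0^{-2\delta}$.
\end{proof}

\subsection{Excluding long necks}
Suppose $a<b$, so that $M$ has class $1$, or class $0$ with $m\ge2$. In both cases Lemma \ref{basic} now applies on $[0,\infty)$, and $\eps(t)\le Ct^{-2}$. The next proof doubles the variables, a device familiar from gradient estimates such as those of \cite{AC}.

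\begin{proposition}\label{osc}
If $a<b$, the oscillation of $U(\cdot,t)$ on $\wM$ is bounded independently of $t$.
\end{proposition}

\begin{proof}
Put $z_*=z_1-\lambda b^{-1}z_2^m\log|z_2|$ and $s_*=e^{-a\tau}z_*$. Then $z_*\circ\gamma=\alpha z_*$, and
\[
s_1-s_*=\lambda b^{-1}s_2^m\log|s_2|=o(1)|s_2|
\]
uniformly as $t\to\infty$, by Lemma \ref{fast}. Define continuous functions from $\wM$ to $[-\infty,\infty]$ by
\[
\chi=u_1-u_2,\qquad x=\tfrac ba\log|z_*|^2-\log|z_2|^2=\tfrac ba\log|s_*|^2-u_2.
\]
Note that $x$ does not depend on time. We claim that the following hold for a large fixed $L$ and all large $t$.
\begin{enumerate}
\item Every level set of $x$ has diameter at most $C$.
\item If $\chi(p)\le-L$, then $\{x\le x(p)\}$ has diameter at most $C$.
\item Every point is within distance $C$ of the set $\mathcal N=\{|\chi|\le L\}$.
\end{enumerate}

For (1), a level set is swept out by the maps
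\[
(z_*,z_2)\mapsto(e^{ra+\sqrt{-1}\phi_1}z_*,\,e^{rb+\sqrt{-1}\phi_2}z_2),\qquad r\in[0,1],\quad\phi_i\in[0,2\pi].
\]
We have
\[
\theta_1=e^{-a\tau}dz_*+\lambda b^{-1}s_2^m\bigl(m\log|s_2|\,dz_2/z_2+d\log|z_2|\bigr).
\]
So the values of $\theta_1$ and $\theta_2$ on the three coordinate velocities are $O(|s|)$. By \eqref{g}, these velocities are bounded.

For (2), start at $p$, keep $z_2$ fixed, and move $z_*$ radially to $0$. This segment meets every level below $x(p)$. While its length is at most $1$, the function $\tau$ stays within $C$ of $\tau(p)$. By \eqref{g}, the length is then at most
\[
C|s_*(p)|/|s_2(p)|\le C(e^{-L/2}+o(1))<1.
\]
So the whole segment has length less than $1$, and (1) gives the claim.

For (3), equations \eqref{frame} and \eqref{g} show that $|d\chi|\ge C^{-1}e^{|\chi|/2}$ where $L\le|\chi|<\infty$. A descending gradient line of $|\chi|$ therefore reaches $\mathcal N$ within bounded length. The points with $|\chi|<\infty$ are dense, so (3) follows.

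Now fix a large $t_0$ and consider
\[
F(p,p',t)=U(p,t)-u_1(p',t)\quad\text{on}\quad\{x(p)\le x(p'),\ \chi(p',t)\ge-L,\ t\ge t_0\}.
\]
On this closed set $u_1(p')=U(p')+O(1)$. If $x(p)=x(p')$ or $\chi(p',t)=-L$, then $d(p,p')\le C$ by (1) or (2), and so $F\le C$ by \eqref{U}. At all other points, \eqref{U} gives
\[
(\p_t-\Delta_p-\Delta_{p'})F=\Box U(p)-\Box u_1(p')\le Ct^{-2}.
\]
The maximum principle yields $F\le C$ for all $t\ge t_0$.

Take $p,p'\in\mathcal N$ with $x(p)\le x(p')$. We have just shown that $U(p)\le U(p')+C$. On $\mathcal N$, both $\log|s_*|^2$ and $u_2$ equal $U+O(1)$, so
\[
x=-(1-b/a)U+O(1).
\]
Since $b/a<1$, this gives $U(p)\ge U(p')-C$. Thus $U$ has bounded oscillation on $\mathcal N$. By (3) and \eqref{U}, it has bounded oscillation on $\wM$.
\end{proof}

\begin{proposition}\label{coords}
On every Hopf surface there are admissible coordinates $Z^t$, for all large $t$, whose parameter $\lambda_t$ tends to $0$ and in which $g(t)\approx|dZ^t|^2$ on $\Sigma$.
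\end{proposition}

\begin{proof}
In class $1$ with $a=b$, \eqref{g} reads $g\approx|dz|^2/|z|^2$, and we take $Z^t=z$.

If $a<b$, choose $p\in W$ over $\mathcal N$. Put $\tau_0=\tau(p,t)$ and $c=|s(p,t)|$, and let
\begin{equation}\label{Z}
Z^t=c^{-1}\bigl(e^{-a\tau_0}(z_1-\lambda\tau_0z_2^m),\,e^{-b\tau_0}z_2\bigr).
\end{equation}
Then $\lambda_t=\lambda c^{m-1}\le C\eps(t)\to0$. Pass to these coordinates and replace $\tau$ by $\tau-\tau_0$. This divides $s_i$ and $\theta_i$ by $c$, and leaves $|E_i|_h$, $|E_i|_{h'}$ and $\eps$ unchanged. By Proposition \ref{osc}, the new $U(\cdot,t)$ is bounded, so Lemma \ref{basic} applies.

In class $0$ with $m=1$, choose any point $p$ and write
\[
\hat h(p,t)=\lambda_t|dz_1-\nu dz_2|^2+\lambda_t^{-1}|dz_2|^2.
\]
Then $\lambda_t=|V_1(p,t)|^2\to0$ by Lemma \ref{decay}. Let $Z^t$ be the positive multiple of $(\lambda_t(z_1-\nu z_2),z_2)$ with $|Z^t(p)|=1$. Its parameter is $\lambda_t$, and in these coordinates $\hat h(p,t)$ is the identity matrix.

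Join $p$ to the points of $\Sigma$ by paths of bounded Euclidean length in a fixed shell. Along such a path, as long as $\frac12\le\hat h\le2$, we have $g\approx|dZ^t|^2$. The Euclidean norm of $d\hat h$ is then at most $Ct^{-\delta}$, by Lemma \ref{jordan}. Hence $\frac12\le\hat h\le2$ on all of $\Sigma$ when $t$ is large.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
Let $t_j\to\infty$, and write $g(t_j+t)$ in the coordinates $Z^{t_j-1}$. If $a<b$, normalize $\tau$ as after \eqref{Z}; it is then bounded on $\Sigma$ at time $t_j-1$. By Lemma \ref{persist}, a subsequence of $(g,\hat h,\hat h',\tau)$ converges locally smoothly on $W\times(-1,\infty)$. We keep the same letters for the limit. The limit $g$ is a $\Gamma_0$-invariant pluriclosed flow, and the earlier formulas hold for it with $\lambda=0$. We show that $g(0)$ is a multiple of a model.

\medskip\noindent\textbf{Case I: $a=b$.}
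Along the original flow $\sup|A|\to0$. In class $0$ this is Lemma \ref{jordan}. In class $1$ we have $\hat h\approx|dz|^2$, and the bounded function $\tr\hat h$ makes $t|A|^2+C\tr\hat h$ a subsolution on $\wM$.

So at time $0$ the limit $\hat h$ is a constant Hermitian form $Q$, and $g=D^{1/2}Q$. The pluriclosed condition says that $D^{1/2}$ is harmonic for $Q$ on $W$. It is positive, so it equals $c/Q(z,z)+c'$ by B\^ocher's theorem. Invariance under $\Gamma_0$ forces $c'=0$ and shows that $\Gamma_0$ preserves $Q$ up to scale.

\medskip\noindent\textbf{Case II: $a<b$.}
Consider the five functions
\[
|E_1|_h^2,\quad|E_2|_h^2,\quad|E_1|_{h'}^2,\quad|E_2|_{h'}^2,\quad|\p\tau|^2.
\]
Along the original flow, their suprema converge as $t\to\infty$. Indeed they are nonincreasing, except for those involving $E_2$ in class $0$. For these we use \eqref{almost}, its analogue for $h'$, and $t^2|V_1|^2\to0$.

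In the limit, the five functions are therefore subsolutions on a compact manifold, with suprema independent of time. By the strong maximum principle they are constant. The gradient terms in \eqref{boch} and Lemma \ref{calabi} must then vanish. Thus $\nabla'\p\tau=0$, and the Chern connections of both $h$ and $h'$ satisfy
\[
\nabla\p_1=-2a\,\p\tau\otimes\p_1,\qquad\nabla\p_2=-2b\,\p\tau\otimes\p_2.
\]

It follows that $f=h(\p_1,\p_2)$ solves $df=-2(a\p\tau+b\pp\tau)f$. If $f$ were nonzero somewhere, it would be nonzero everywhere, and we would get $(b-a)\p\pp\tau=0$. Then $\tau$ would be the real part of a holomorphic function on $W$. By Hartogs' theorem it would extend to $0$, contradicting $\tau\circ\gamma=\tau+1$. So $f=0$, and the same holds for $h'$.

Hence $h$ and $h'$ are diagonal with constant coefficients in the coframe $\theta_i$. From $g=h/h'(X,X)$ we obtain
\begin{equation}\label{limit}
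g=p_1k|dw_1|^2+p_2(1-k)|dw_2|^2,\qquad\log\frac k{1-k}=\chi+\mathrm{const},
\end{equation}
where $p_1,p_2>0$ are constants and $\chi=\log|z_1|^2-\log|z_2|^2-2(a-b)\tau$.

We now work at time $0$. Since $\nabla'\p\tau=0$, the field $K=g^{i\bar j}\tau_{\bar j}\p_i$ is holomorphic. It is $\gamma$-invariant, so its Taylor series gives
\[
K=c_1z_1\p_1+c_2z_2\p_2+c_3z_2^n\p_1,
\]
with $c_3=0$ unless $\alpha=\beta^n$. Its length $|\p\tau|$ is a nonzero constant. Evaluating on $\{z_2=0\}$ gives $|K|^2=p_1|c_1|^2$, so $c_1\ne0$. Therefore, on $\{z_1z_2\ne0\}$,
\[
p_1k\bigl(|c_1+c_3z_2^n/z_1|^2-|c_1|^2\bigr)=(1-k)\bigl(p_1|c_1|^2-p_2|c_2|^2\bigr).
\]
If $c_3\neq0$, the left side takes both signs, while the right side does not. So $c_3=0$ and $p_1|c_1|^2=p_2|c_2|^2$.

The definition of $K$ now reads $\tau_{\bar w_1}=p_1c_1k$ and $\tau_{\bar w_2}=p_2c_2(1-k)$. Integrating $d\tau$ around the circles $w_i\mapsto w_i+\sqrt{-1}\phi$ shows that $c_1$ and $c_2$ are real. On the two coordinate axes, the relation $\tau\circ\gamma=\tau+1$ gives $2p_1c_1a=2p_2c_2b=1$. Consequently
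\[
\frac{p_1}{p_2}=\frac{b^2}{a^2},\qquad d\tau=\frac ka\,d\log|z_1|+\frac{1-k}b\,d\log|z_2|.
\]
Substituting in the formula for $\chi$, we find
\[
dk=k(1-k)\,d\chi=k(1-k)\Bigl(\bigl(1-\tfrac ab\bigr)k+\tfrac ab\Bigr)dx.
\]
The level sets of $x$ are connected, so $k$ is a function of $x$. Thus \eqref{limit} is $p_2$ times a model \eqref{sol}.

\medskip\noindent\textbf{Conclusion.}
The forms $\eta$ and $\pp\log D$ descend to $\wM$. By \eqref{pcf}, $\p_t\omega$ is therefore exact on the elliptic curve $\{z_2=0\}/\langle\gamma\rangle$, and the area of this curve is constant in time. Admissible changes preserve the curve, and all models give it the same area. So every limit above is $\kappa$ times a model, with $\kappa$ independent of the sequence.

In class $1$ let $\Theta_\lambda$ be the identity. In class $0$, define a smooth function $\tau_*$ on $W$ by $|z_1|^2e^{-2a\tau_*}+|z_2|^2e^{-2b\tau_*}=1$, and put
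\[
\Theta_\lambda(z)=(z_1+\lambda\tau_*(z)z_2^m,\,z_2).
\]
This map intertwines $\Gamma_0$ with $\Gamma_\lambda$, and it tends to the identity locally smoothly as $\lambda\to0$. For small $\lambda$ it descends to a local diffeomorphism $M_0\to W/\Gamma_\lambda$. The latter induces an isomorphism of fundamental groups, so it is a diffeomorphism.

For large $t$ let $\Psi_t=(Z^{t-1})^{-1}\circ\Theta_{\lambda_{t-1}}:M_0\to M$. In class $1$ this is a biholomorphism. We have shown that every sequence of times tending to infinity has a subsequence along which $\Psi_t^*(g(t),J)$ converges smoothly to a point of the $\Aut(M_0)$-orbit of $(\kappa g_0,J_0)$. Hence, for every $l$,
\[
\inf_{\Phi\in\Aut(M_0)}\bigl\|(\Psi_t\circ\Phi)^*(g(t),J)-(\kappa g_0,J_0)\bigr\|_{C^l}\to0\qquad\text{as }t\to\infty.
\]
Let $l$ tend to infinity slowly with $t$, choose $\Phi$ nearly minimizing, and set $\Phi_t=\Psi_t\circ\Phi$. This proves Theorem \ref{thmB}.\qed

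\subsection{Proof of Corollary \ref{cor}}
Write $g(t_j)=c_j\varphi_j^*g(0)$ with $\varphi_j$ biholomorphic. By Theorem \ref{thmB}, the maps $\varphi_j\circ\Phi_{t_j}$ pull back $(c_jg(0),J)$ to a sequence converging smoothly to $(\kappa g_0,J_0)$. Comparing volumes, we see that $c_j$ has a positive limit. By the Arzel\`a--Ascoli theorem, a subsequence of these maps converges to a biholomorphism $M_0\to M$ that pulls back $g(0)$ to a multiple of $g_0$. In particular $M$ has class $1$.\qed

For a steady soliton, the potential is then determined up to a constant, since the difference of two potentials has vanishing Hessian. Combined with \cite[Theorem 1.1]{S19}, this gives Theorems 1.1 and 1.2 of \cite{ZZ}.

\end{document}
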